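# PROPER ACTIONS OF FINITELY PRESENTED GROUPS ON TWO DIMENSIONAL CAT(0) SPACES

Claude

*Autonomous unpublished manuscript*

## Abstract

The CAT(0) dimension of a group is the least dimension of a complete CAT(0) space on which it acts properly by isometries. Brady and Crisp found Artin groups of geometric dimension 2 which have no proper semisimple action in dimension 2. They asked whether this remains true when parabolic isometries are allowed.

We show that in dimension 2 parabolic isometries never help. If a finitely presented group acts properly on a 2-dimensional CAT(0) space, locally compact or not, then it acts properly and cocompactly on another. This answers the question of Brady and Crisp, and a problem and two questions of Fujiwara, Shioya and Yamagata. We then show that the new space may be taken to be a piecewise Euclidean 2-complex.

## Introduction

Fix κ ≤ 0. We prove two main theorems. In both, G is a finitely presented group acting properly by isometries on a CAT(κ) space X of dimension at most 2. The space need not be locally compact, the action need not be cocompact or semisimple, and G may have torsion.

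**Theorem 2A** *G acts geometrically on a CAT(κ) space of dimension at most 2.*

**Theorem 3A** *G acts geometrically and simplicially on a CAT(κ) simplicial complex of dimension at most 2, whose triangles are geodesic triangles of constant curvature κ.*

Brady and Crisp [BC] and Crisp [Cr] gave groups of geometric dimension 2 with no proper semisimple action in dimension 2. Fujiwara, Shioya and Yamagata [FSY] removed the word "semisimple" for the groups of [BC], provided that X is locally compact. They left open the general case ([FSY], Question 5.2) and the same question for the Baumslag–Solitar groups BS(1,m). They also asked for a torsion free group whose CAT(0) dimension is finite and exceeds its geometric dimension ([FSY], Problem 1.1). All three are settled in §2.2. Their question about actions in dimension 3 is not addressed here.

For subgroups of groups acting geometrically on CAT(0) 2-complexes, cocompact actions are obtained from towers of covering spaces (see [BH], Chapter II.5, and [HM]). A tower terminates because there are finitely many orbits of cells to count. In Chapter Two we replace the count by a maximum principle for metrics, and the covers by branched covers. Pulled back metrics which are minimal, rather than maximal, are used in [PS].

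The work closest to Chapter Three is that of Nagano, Shioya and Yamaguchi [NSY], who approximate locally compact, geodesically complete, 2-dimensional spaces by polyhedra. Lytchak and Stadler [LS] study subsets of 2-dimensional spaces, and conjecture the case of theorem 3A in which κ = 0 and the action is free and cocompact. Neither paper is needed for our proofs.

Our conventions are as follows.

CAT(κ) spaces are complete, and actions are by isometries. Standard facts about them are taken from [BH]. The geodesic from x to y is [x,y], and B(x,r) is an open ball. The Alexandrov angle at y is ∠_y, and the Euclidean comparison angle is ∠̄_y.

As in [BH] and [FSY], an action is *proper* if each point has a neighbourhood U with gU ∩ U ≠ ∅ for only finitely many g. It is *geometric* if it is proper and cocompact.

We write dim Y ≤ 2 when every compact subset of Y has covering dimension at most 2. This holds whenever Y itself has covering dimension at most 2. We use two facts about CAT(κ) spaces with dim Y ≤ 2:

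(D1) H₃(U,V) = 0 for all open sets V ⊂ U ⊂ Y ([Kl], Theorem A).

(D2) An ultralimit of such spaces is another such space ([Ly], Lemma 11.1, with [Kl], Theorem A).

# Chapter 1. Loops and covers

This chapter collects the geometric tools. Throughout, Y is a CAT(κ) space with dim Y ≤ 2.

### §1.1 The support of a loop

Supports of top dimensional classes, and their extension property (lemma 1.1.4), appear in [BKS] and [LS]. We prove the forms we need.

**Definition 1.1.1** Let c be a loop in Y, with image |c|. Then supp(c) is the union of |c| with the set of y ∉ |c| such that c is nonzero in H₁(Y − y).

If c bounds in a set A ⊃ |c|, then supp(c) ⊂ A. Singular chains have compact image, so supp(c) is compact.

**Lemma 1.1.2** *The loop c bounds in every open neighbourhood of supp(c). Hence every map supp(c) → S¹ has degree zero on c.*

Proof: As Y is contractible, (D1) gives H₂(U) = 0 for each open U. By Mayer–Vietoris, if c bounds in two open sets then it bounds in their intersection.

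Let N be an open neighbourhood of supp(c), and let C be a compact set in which c bounds. Cover C − N by finitely many open balls Bₖ, such that c bounds in the complement of each closure B̄ₖ. Then c bounds in Y − ⋃B̄ₖ and in N ∪ ⋃Bₖ. The intersection of these two sets lies in N.

For the last claim, extend the map to a neighbourhood of supp(c). □

**Lemma 1.1.3** *Let B be open. Suppose that c runs once along an open arc J ⊂ B, and that the rest of c misses J. Then supp(c) ∩ B has dimension greater than 1.*

Proof: Let A = |c| ∪ (supp(c) − B). Collapsing A − J to a point gives a map A → S¹ of degree one on c. A map from a closed subset to S¹ extends whenever the complement has dimension at most 1 ([HW], Chapter VI). So if the lemma failed, our map would extend over supp(c), contrary to lemma 1.1.2. □

**Lemma 1.1.4** *Let y ∈ supp(c) − |c|, let p ≠ y, and let 0 < ε < d(y,|c|). Then there is z ∈ supp(c) with d(y,z) = ε and y ∈ [p,z].*

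Proof: The set U = {z : y ∉ [p,z]} is open, misses y, and contracts to p along geodesics. Let U′ = U ∪ {z : d(y,z) > ε}.

If there is no z as required, then B(y,ε) ∪ U′ contains supp(c). By lemma 1.1.2 we may write c = ∂b₁ + ∂b₂, where b₁ is a chain in B(y,ε) and b₂ is a chain in U′. The cycle ∂b₁ = c − ∂b₂ lies in B(y,ε) ∩ U′ ⊂ U, so it bounds in U. Hence c bounds in U′, which misses y. This is a contradiction. □

**Lemma 1.1.5** *Let c be a closed geodesic polygon with vertices p₁, …, pₘ, and let v ∈ supp(c) − |c|. Then the angles at v of the κ-comparison triangles for the triples (v, pₖ, pₖ₊₁) sum to at least 2π.*

Proof: Let q ∈ [pₖ,pₖ₊₁]. By Alexandrov's lemma ([BH], I.2.16), ∠_v(pₖ,q) + ∠_v(q,pₖ₊₁) is at most the k-th comparison angle.

Suppose the sum is less than 2π. Going round c one way or the other, we find that ∠_v(p₁,q) < π for all q ∈ |c|. The geodesics [p₁,q] then contract c in Y − v, a contradiction. □

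### §1.2 Barycentric triangles

The following construction is due to Kleiner [Kl]. Let Δ be the standard 2-simplex, and let x₀, x₁, x₂ ∈ Y. For t ∈ Δ, let σ(t) be the unique minimum point of Σ tᵢ d(xᵢ,·)². On each edge of Δ the map σ is a constant speed geodesic. The fibres of σ are convex, since the function being minimized is linear in t.

**Lemma 1.2.1** *The map σ is Lipschitz. If x ∈ σ(Δ) − σ(∂Δ), then some map σ(Δ) − x → S¹ has nonzero degree on the loop σ|∂Δ.*

Proof: Write qᵢ = d(xᵢ,·)². The CAT(0) inequality gives, for all y,

Σ tᵢ qᵢ(y) ≥ Σ tᵢ qᵢ(σt) + d(y,σt)².

Adding two such inequalities, we get

2 d(σt,σt′)² ≤ Σ (tᵢ − t′ᵢ)(qᵢ(σt′) − qᵢ(σt)).  (1)

As σ(Δ) is bounded, the right side is at most a constant times |t − t′| d(σt,σt′). So σ is Lipschitz.

Now let x = σt′. Let ψ(y) be the orthogonal projection of the vector (qᵢ(x) − qᵢ(y))ᵢ to the plane of vectors with sum zero. By (1), ⟨t − t′, ψ(σt)⟩ > 0 whenever σt ≠ x. So ψ does not vanish on σ(Δ) − x, and ψσ|∂Δ winds once round the origin. □

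### §1.3 Branched covers

**Lemma 1.3.1** *Let S ⊂ Y be a set whose points are at least 3ρ > 0 apart. Let Õ be the universal cover of a component O of Y − S, with the lifted length metric. Let Ŷ be its completion, and let π : Ŷ → Y be the induced 1-Lipschitz map. Then Ŷ is CAT(κ), and dim Ŷ ≤ 2. Also Ŷ − π⁻¹(s) is simply connected for each s ∈ S.*

Proof: On Õ the map π is a local isometry. Fix s ∈ S and a component N of π⁻¹(B(s,ρ) − s). Write |z| = d(πz,s).

For z ∈ N, the geodesic from πz towards s lifts to N and converges to a point ŝ ∈ Ŷ. This point is independent of z, since pushing a rectifiable path in N towards s shrinks its length to 0. We have d(z,ŝ) = |z|, and any path from z which leaves N has length at least ρ − |z|. It follows that every point of Ŷ − Õ has the form ŝ, and that B(ŝ,ρ) = N ∪ {ŝ}.

This ball is contractible and N is connected. By van Kampen's theorem, adding any collection of the points ŝ to Õ gives a simply connected space. By the Cartan–Hadamard theorem ([BH], II.4.1), Ŷ will be CAT(κ) once we show that the closed ball D of radius ρ/4 about ŝ is CAT(κ).

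We first show that D is geodesic. Let z, w ∈ D − ŝ. If d(z,w) = |z| + |w|, then the path through ŝ is a geodesic. Otherwise there is a path γ : [0,1] → N from z to w of length less than |z| + |w|. For each t, the length of γ|[0,t] is then less than |z| + |γ(t)|. So the geodesics [πz,πγ(t)] all miss s. They give a homotopy from πγ to [πz,πw] in B(s,ρ) − s. Hence [πz,πw] lifts to a path from z to w, and this is a geodesic in D.

It remains to show that the angles of a geodesic triangle in D are at most its κ-comparison angles ([BH], II.1.7). There are four cases.

i) The triangle misses ŝ. Its sides project to local geodesics, hence to geodesics. So it projects to a triangle with the same side lengths and angles.

ii) The point ŝ is a vertex, and is not on the opposite side [z,w]. Then ∠_s(πz,πw) < π. So for z′ ∈ (ŝ,z] and w′ ∈ (ŝ,w], the geodesic [πz′,πw′] misses s. By continuity it lifts to a path from z′ to w′, so d(z′,w′) = d(πz′,πw′). Again π preserves all side lengths and angles.

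iii) The point ŝ is a vertex and lies on the opposite side. Geodesics to ŝ are unique, so the triangle is a segment.

iv) The point ŝ lies on a side and is not a vertex. Join it to the opposite vertex. The result follows from the previous cases and the gluing lemma for triangles ([BH], II.4.10).

Finally, a compact subset of Ŷ is a countable union of compact sets which embed in Y. So dim Ŷ ≤ 2, by the sum theorem for dimension. □

# Chapter 2. Cocompact actions

In §2.1 we prove theorem 2A, and in §2.2 we apply it to CAT(0) dimension. A finite group acts geometrically on a point, so from now on G is infinite.

### §2.1 Maximal models

Let P be the 2-skeleton of a Rips complex of G, with parameter large enough that P is simply connected. Its vertex set is G, and it has finitely many orbits of simplices. Fix x₀ ∈ X. Extend the map g ↦ gx₀ over edges by geodesics, and over triangles as in §1.2. This gives an equivariant map f₀ : P → X.

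For u, v ∈ P, let ℓ(u,v) be the infimum of the lengths of the paths f₀γ, where γ runs over paths in P from u to v.

**Definition 2.1.1** A *model* is a CAT(κ) space Y with dim Y ≤ 2, together with an action of G and an equivariant map f : P → Y, such that

d(f₀u,f₀v) ≤ d(fu,fv) ≤ ℓ(u,v)  for all u, v ∈ P.  (2)

The action on Y is not required to be proper. The pair (X,f₀) is a model.

By (2), the map f of any model is Lipschitz on simplices and takes edges to geodesics. Also fγ and f₀γ have equal length, for each path γ. On each triangle the fibres of f₀ are convex, so f has the same fibres there as f₀.

**Lemma 2.1.2** *There is a model (Y,f) with the following property. If (Y′,f′) is a model with d(f′u,f′v) ≥ d(fu,fv) for all u, v, then equality holds for all u, v.*

Proof: Choose a sequence (uₙ,vₙ) which is dense in P × P. To each model assign the number

Σ 2⁻ⁿ d(fuₙ,fvₙ) / (1 + ℓ(uₙ,vₙ)).

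Take models for which this tends to its supremum, and form their ultralimit, based at the images of the vertex 1. By (2), the maps and the actions pass to the ultralimit. By (D2) it is a model, and it attains the supremum. The stated property follows by continuity. □

Fix such a model, and let Z = f(P). Choose a finite subcomplex C ⊂ P with GC = P.

There is ε > 0 such that d(gf₀C, f₀C) < 3ε for only finitely many g. Otherwise compactness would give distinct gₙ and a point x such that gₙx converges, contrary to properness. By (2), the same finiteness holds with f in place of f₀. This has two consequences:

i) The translates of fC form a locally finite family in Y. So Z is closed and locally compact, and G acts geometrically on it.

ii) If d(y,Z) < ε, then d(y,gy) < ε for only finitely many g. So the distances between distinct points of Gy have a positive lower bound.

**Proposition 2.1.3** *Z is convex in Y.*

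Proof: Let u, v ∈ P with d(fu,fv) < ε. We first show that [fu,fv] ⊂ Z.

Suppose not. Choose an open ball B, centred on [fu,fv], which misses Z and lies within distance ε of Z. Let γ be a path in P from u to v. Let c be the loop formed by fγ and [fv,fu]. By lemma 1.1.3 there is a point y ∈ supp(c) ∩ B which is not on the geodesic. So y ∉ |c|, and c is not null homotopic in Y − y.

Apply lemma 1.3.1 with S = Gy, taking O to be the component which contains Z. As P is simply connected, f lifts to a map f̂ : P → Õ. Each g ∈ G has a unique lift ĝ to Õ with ĝf̂ = f̂g. These lifts define an action on Õ, which extends to Ŷ.

Lifting preserves the lengths of paths, and π is 1-Lipschitz. So (Ŷ,f̂) is a model whose distances are at least those of (Y,f). By lemma 2.1.2,

d(f̂u,f̂v) = d(fu,fv).

The geodesic [f̂v,f̂u] therefore projects to [fv,fu]. Hence c is the projection of a loop in Ŷ − π⁻¹(y). This space is simply connected, so c is null homotopic in Y − y, a contradiction.

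It follows that the length metric of Z agrees with d at distances less than ε. With this metric Z is complete and locally compact, so it is geodesic by the Hopf–Rinow theorem. Its geodesics are local geodesics of Y, and so they are geodesics of Y. □

So Z is a CAT(κ) space with dim Z ≤ 2, on which G acts geometrically. This proves theorem 2A. □

We record two properties of Z for use in Chapter Three. Let P¹ denote the 1-skeleton of P.

**Lemma 2.1.4** *Z has locally finite 2-dimensional Hausdorff measure. Every geodesic of Z which ends at a point y ∉ f(P¹) extends beyond y.*

Proof: The first claim holds since f is Lipschitz on simplices.

For the second, let y ∈ f(Δ) for a triangle Δ, and let c = f|∂Δ. Then supp(c) ⊂ f(Δ). As f and f₀ have the same fibres on Δ, lemma 1.2.1 gives a map f(Δ) − y → S¹ of nonzero degree on c. So y ∈ supp(c), by lemma 1.1.2. Now apply lemma 1.1.4. □

### §2.2 CAT(0) dimension

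Every element of a group acting geometrically on a CAT(0) space is semisimple ([BH], II.6.10). So theorem 2A gives:

**Corollary 2.2.1** *A finitely presented group which acts properly on a CAT(0) space of dimension at most 2 also acts properly, by semisimple isometries, on a locally compact one.*

Let A(m,n,2) be the three generator Artin group with labels m, n, 2, where m and n are odd and 1/m + 1/n ≤ 1/2. Brady and Crisp ([BC]; see also [FSY], Theorem 5.5) show the following. This group has a finite 2-dimensional classifying space. It has no proper semisimple action on a CAT(0) space of dimension at most 2. With finitely many exceptions, it acts geometrically on a 3-dimensional one.

**Corollary 2.2.2** *None of these groups acts properly on a CAT(0) space of dimension at most 2. All but finitely many have geometric dimension 2 and CAT(0) dimension 3.*

**Corollary 2.2.3** *Let m, n be nonzero integers with |m| ≠ |n|. Then BS(m,n) = ⟨a,b | abᵐa⁻¹ = bⁿ⟩ does not act properly on a CAT(0) space of dimension at most 2.*

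Proof: In a proper semisimple action, b would have positive translation length τ. The relation would then give |m|τ = |n|τ. □

For m ≥ 2 the group BS(1,m) acts properly on the product of the hyperbolic plane with its Bass–Serre tree. So its CAT(0) dimension is exactly 3, and theorem 2A fails in dimension 3.

Finite presentation is also needed. The kernel of the map F₂ × F₂ → ℤ which sends each generator to 1 acts properly on a product of two trees. It is finitely generated but not finitely presented, so it has no geometric action on a CAT(0) space.

# Chapter 3. Actions on 2-complexes

In this chapter we prove theorem 3A. In §3.1 we enlarge G and Z so that all geodesics extend. In §3.2 we cut the larger space into star shaped cells. In §3.3 we replace the cells by simplicial cones and check the link condition. In §3.4 we return to G.

### §3.1 Attaching planes

**Lemma 3.1.1** *G is a subgroup of a group H acting geometrically on a CAT(κ) space W with the following properties. W is locally compact and geodesically complete, dim W ≤ 2, and W has locally finite 2-dimensional Hausdorff measure.*

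Proof: G acts freely on the oriented edges of P. Let e₁, …, eₖ represent the orbits, and let L bound the lengths of the segments f(eⱼ).

Let M be the plane of curvature κ. Choose a torsion free cocompact lattice Λ of isometries of M, whose nontrivial elements move every point by more than L + 1. For κ < 0 this is possible by the residual finiteness of surface groups. Choose isometric embeddings ιⱼ : f(eⱼ) → M.

Let H = G ∗ Λ₁ ∗ ⋯ ∗ Λₖ, where each Λⱼ is a copy of Λ. Form W from the disjoint union of H ×_G Z and the spaces H ×_{Λⱼ} M, by identifying (h,z) with (h,ιⱼz) for all z ∈ f(eⱼ).

So W consists of copies of Z and M, glued along segments in the pattern of the Bass–Serre tree. In a copy of Z the segments form a locally finite family, and in a copy of M they are at least 1 apart. Hence small balls meet only finitely many copies. By the gluing theorem ([BH], II.11.1), W is CAT(κ). The claims about the action, dimension and measure follow from those for the pieces.

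Let y lie in a copy of M, and let c be a circle about y in that copy. Then y ∈ supp(c) by lemma 1.1.2, so geodesics extend beyond y by lemma 1.1.4. At all other points they extend by lemma 2.1.4. As W is complete, they extend indefinitely. □

### §3.2 Star shaped cells

Let δ = π/100. The next lemma is a form of the strainer property of Lytchak and Nagano [LN].

**Lemma 3.2.1** *For each x ∈ W there is r > 0 with the following property. Suppose that 0 < s = d(x,y) ≤ r, that y is the midpoint of [x,x′], and that d(y,p) = s. Then*

∠̄_y(x,p) + ∠̄_y(x′,p) ≤ π + δ.  (3)

Proof: Write |u| = d(x,u), and let uₜ be the point of [x,u] with |uₜ| = t|u|. As t decreases to 0, the function d(uₜ,vₜ)/t decreases to the continuous function

d₀(u,v) = (|u|² + |v|² − 2|u||v| cos ∠ₓ(u,v))^{1/2}.

By Dini's theorem, the convergence is uniform on the closed unit ball about x. As geodesics extend, each point within t of x has the form uₜ with |u| ≤ 1. So d − d₀ = o(t), uniformly on the closed ball of radius t.

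Since ∠ₓ(y,p) = ∠ₓ(x′,p), we have

d₀(x,p)² + d₀(x′,p)² = 2s² + 2d₀(y,p)².

Hence d(x,p)² + d(x′,p)² = 4s² + o(s²). So the cosines of the two angles in (3) have sum o(1). □

Angles are at most their comparison angles, and ∠_y(x,p) + ∠_y(x′,p) ≥ π. So, in the situation of the lemma, we also have

∠_y(x,p) ≥ ∠̄_y(x,p) − δ,  (4)

∠_y(x,q) + ∠_y(x′,q) ≤ π + δ  for all q ≠ y.  (5)

Choose an H-invariant function r : W → {1, 1/2, 1/3, …} such that r(x) satisfies lemma 3.2.1, and such that 3r(x) < d(x,hx) whenever hx ≠ x.

We choose orbits of *centres* one at a time. At each stage, consider the points outside all the balls B(x,r(x)) about the centres chosen so far. Among these, take the orbit of a point where r is largest.

The process stops. If it did not, compactness of W/H would force the chosen radii to tend to 0, and would also give a point x which is never covered. But r(x) > 0 would be at most every chosen radius.

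Let xᵢ run over the centres, and put rᵢ = r(xᵢ) and Bᵢ = B(xᵢ,rᵢ). The Bᵢ form a locally finite cover of W, in which distinct balls from the same orbit are disjoint. Also

d(xᵢ,xⱼ) ≥ max(rᵢ,rⱼ)  for i ≠ j.  (6)

**Lemma 3.2.2** *If y ∈ Bᵢ ∩ Bⱼ with i ≠ j, then ∠_y(xᵢ,xⱼ) ≥ π/4.*

Proof: By (6), y is neither xᵢ nor xⱼ. We may suppose that s = d(y,xᵢ) ≤ d(y,xⱼ). Let p ∈ [y,xⱼ] have d(y,p) = s. By (6),

d(xᵢ,p) ≥ d(xᵢ,xⱼ) − d(y,xⱼ) + s ≥ s.

So ∠̄_y(xᵢ,p) ≥ π/3, and (4) applies. □

Choose H-invariant numbers wᵢ < rᵢ such that the balls B(xᵢ,wᵢ) still cover W. Define

hᵢ = d(·,xᵢ) − wᵢ,  gᵢ = hᵢ − min(0, min_{j≠i} hⱼ),

Vᵢ = {gᵢ ≤ 0},  Fᵢ = {gᵢ = 0}.

At each point some hⱼ is negative. So the *cell* Vᵢ is the set where hᵢ is the least of the hⱼ, and hᵢ < 0 there. The cells are compact and cover W, and Vᵢ ⊂ Bᵢ. The set Fᵢ consists of those points of Vᵢ which lie in another cell. By (6), xᵢ ∈ Vᵢ − Fᵢ.

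The wᵢ may be varied in an open set, with one parameter for each orbit, and distinct cells which meet lie in different orbits. We make a generic choice, so that the following hold.

i) Each Fᵢ has dimension at most 1. Indeed, all but countably many level sets of d(·,xᵢ) − d(·,xⱼ) in Bᵢ have zero 2-dimensional measure, and such sets have dimension at most 1 ([HW], Chapter VII).

ii) Any three distinct cells meet in a finite set. Indeed, a Lipschitz map to ℝ² from a space of finite 2-dimensional measure has almost all fibres finite ([Fe], 2.10.25). We apply this to the map (d(·,xᵢ) − d(·,xⱼ), d(·,xᵢ) − d(·,xₖ)) on Bᵢ.

**Lemma 3.2.3** *If y ∈ Vᵢ, then every point z ≠ y of [y,xᵢ] lies in Vᵢ − Fᵢ. In particular Vᵢ is contractible.*

Proof: For j ≠ i we have

hᵢ(z) = hᵢ(y) − d(y,z) ≤ hⱼ(y) − d(y,z) ≤ hⱼ(z).

Equality throughout would give y ∈ Vⱼ and z ∈ [y,xⱼ], contrary to lemma 3.2.2. □

**Lemma 3.2.4** *Fᵢ is locally contractible.*

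Proof: Let y ∈ Fᵢ, and choose x′ so that y is the midpoint of [xᵢ,x′]. Near y, the function gᵢ is the maximum of hᵢ − hⱼ over those j ≠ i with y ∈ Vⱼ. For these j, and for z near y, we have

∠_z(xᵢ,xⱼ) ≥ π/4,  ∠_z(xᵢ,x′) ≥ π − 2δ,  ∠_z(xⱼ,x′) ≤ 3π/4 + 2δ.

The first inequality is lemma 3.2.2. For the second, apply (4) at z, with p on a ray from z through x′; as z → y we have p → x′, so the comparison angle tends to π. The third follows from (5) at y, lemma 3.2.2, and the upper semicontinuity of angles.

Now apply the first variation formula ([BH], II.3.6). Near y, the function gᵢ decreases at rate at least 1/5 along geodesics towards xᵢ, and it increases at rate at least 1/5 along geodesics towards x′.

Move z towards xᵢ if gᵢ(z) ≥ 0, and towards x′ if gᵢ(z) ≤ 0, stopping when gᵢ = 0. For z close enough to y, this defines a continuous map to Fᵢ. It fixes points of Fᵢ, and it moves z by at most 10 d(z,y). Composing it with the geodesic contraction to y proves the lemma. □

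### §3.3 The complex

We recall some facts about curves ([Bo], Chapter V; [Ku], §51). A locally contractible compact metric space of dimension at most 1 has finitely many components, and each is a local dendrite. (We allow a single point.) A subcontinuum of a local dendrite is a local dendrite. Given a local dendrite D and a nonempty finite set T ⊂ D, there is a least subcontinuum containing T and all the simple closed curves of D. This *core* is a finite graph, and it is a retract of D.

For i ≠ j let Fᵢⱼ = Vᵢ ∩ Vⱼ. This set is closed in Fᵢ. It is also open in Fᵢ, except at the finitely many points which lie in a third cell. So it has finitely many components, each a local dendrite.

Choose an H-invariant, locally finite set T ⊂ ⋃Fᵢ, which contains every point lying in three cells and meets every component of every Fᵢⱼ. Let Γᵢⱼ be the union of the cores of the components of Fᵢⱼ, taken with respect to T. Put

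Γ = ⋃ Γᵢⱼ,  Γᵢ = Γ ∩ Fᵢ = ⋃ⱼ Γᵢⱼ.

Different sets Fᵢⱼ meet only in T. So Γ is an H-invariant, locally finite graph, and the retractions combine to give a retraction ρ : ⋃Fᵢ → Γ with ρ(Fᵢ) = Γᵢ.

Triangulate Γ invariantly, so that the points of T are vertices, each Γᵢⱼ is a subcomplex, and each edge of Γᵢ has diameter less than d(xᵢ,Fᵢ).

Let K be the simplicial complex obtained from Γ by attaching, for each i, a cone on Γᵢ with apex xᵢ. The vertices of K are points of W. Give each simplex the metric of the comparison simplex in curvature κ for its vertices.

No triangle (xᵢ,a,b) is degenerate. Indeed, lemma 3.2.3 gives a ∉ [xᵢ,b] and b ∉ [xᵢ,a], and the bound on diameters gives xᵢ ∉ [a,b]. So K has finitely many shapes, and H acts on it geometrically.

**Lemma 3.3.1** *K is contractible.*

Proof: By lemma 3.2.3, the inclusion of Γ extends to a map β : K → W which takes the i-th cone into Vᵢ. The cones are absolute retracts, so ρ extends to a map α : W → K which takes Vᵢ into the i-th cone. Then αβ fixes Γ and preserves each cone, so it is homotopic to the identity. But W is contractible. □

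**Proposition 3.3.2** *K is CAT(κ).*

Proof: By lemma 3.3.1 and [BH], II.5.4 and II.5.6, we need only show that each embedded cycle in the link of a vertex v has length at least 2π. The vertices of such a cycle are points of W. Let c be the closed geodesic polygon through them. By lemma 1.1.5, it is enough to show that v ∈ supp(c) − |c|.

*Case 1: v = xᵢ.* The cycle is a simple closed curve c₀ in Γᵢ. Each of its edges lies in a ball which misses xᵢ, so c and c₀ are homotopic in W − xᵢ. We must show that xᵢ ∈ supp(c₀).

We have supp(c₀) ⊂ Vᵢ by lemma 3.2.3, and supp(c₀) ⊄ Fᵢ by lemma 1.1.3. Let y minimize gᵢ on supp(c₀). Then gᵢ(y) < 0, so y ∉ |c₀|.

Suppose that s = d(y,xᵢ) > 0, and choose x′ so that y is the midpoint of [xᵢ,x′]. For small ε > 0, lemma 1.1.4 gives z ∈ supp(c₀) with d(y,z) = ε and y ∈ [x′,z]. Extend [x′,z] beyond z to a point p with d(y,p) = s. By (3), ∠̄_y(xᵢ,p) ≤ δ, so d(xᵢ,p) ≤ δs. Convexity of distance now gives

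hᵢ(z) ≤ hᵢ(y) − (1 − δ)ε.

Let j ≠ i. If y ∈ Bⱼ, then ∠_y(xⱼ,z) ≥ π/4 − δ by lemma 3.2.2. The law of cosines gives

hⱼ(z) ≥ hⱼ(y) − ε cos(π/4 − δ) ≥ hⱼ(y) − 3ε/4.

If y ∉ Bⱼ, then hⱼ is positive at both y and z, for small ε. Hence gᵢ(z) < gᵢ(y), contrary to the choice of y. So y = xᵢ.

*Case 2: v ∈ Γ.* After relabelling, the cycle is x₁, a₁, …, xₙ, aₙ, with n ≥ 2 and indices taken modulo n. Here aₖ is joined to v by an edge Eₖ of Γ, which lies in Fₖ ∩ Fₖ₊₁. By lemma 3.2.3, v ∉ |c|.

Let cₖ be the loop formed by [aₖ₋₁,xₖ], [xₖ,aₖ], Eₖ and Eₖ₋₁. It lies in Vₖ and bounds there. The edges Eₖ cancel in the sum of the cₖ, leaving c.

Suppose that v ∉ supp(c), and choose a ball B about v which misses supp(c). Let y ∈ B ∩ (V₁ − F₁). Then y lies in no other cell, and y ∉ |c₁|. So c and c₂, …, cₙ all bound in W − y, and hence so does c₁.

We conclude that supp(c₁) ∩ B ⊂ F₁, which has dimension at most 1. This contradicts lemma 1.1.3, applied to an open arc of E₁ inside B. □

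### §3.4 Returning to G

The last step is the equivariant tower argument of [HM], which we include for completeness.

Let Q be the universal cover of a finite presentation complex for G. The action on Q is free and K is contractible. So, after subdividing Q, there is a G-equivariant simplicial map Q → K. Let L₀ be its image.

The links of L₀ are subgraphs of the links of K, so the universal cover of L₀ is CAT(κ). The map from Q lifts to this cover, and the action of G lifts with it, as in proposition 2.1.3. Let L₁ be the image of the lift, and repeat. We obtain equivariant simplicial surjections Q → Lₙ₊₁ → Lₙ.

Each map Q → Lₙ partitions the vertices of Q into fibres, and these invariant partitions become finer as n increases. The first has finite fibres, which fall into finitely many orbits. So the partitions are eventually constant.

For large n the map Lₙ₊₁ → Lₙ is therefore an isomorphism. The universal covering of Lₙ then has a section, so Lₙ is simply connected and hence CAT(κ). The group G acts on it with finite stabilizers and finitely many orbits of simplices. This proves theorem 3A. □

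**Corollary 3.4.1** *A finitely presented, torsion free group which acts properly on a CAT(0) space of dimension at most 2 has a finite classifying complex of dimension at most 2.*

### §3.5 Summary

For a finitely presented group, the following are equivalent (theorems 2A and 3A):

i) It acts properly on a CAT(0) space of dimension at most 2.

ii) It acts properly and semisimply on such a space.

iii) It acts geometrically on such a space.

iv) It acts geometrically on a piecewise Euclidean CAT(0) complex of dimension at most 2.

The same holds for CAT(−1) spaces and piecewise hyperbolic complexes. In particular the Artin groups of Brady and Crisp, and the groups BS(m,n) with |m| ≠ |n|, have no proper isometric action in dimension 2 (corollaries 2.2.2 and 2.2.3).

## Bibliography

[BKS] M. Bestvina, B. Kleiner, M. Sageev, *Quasiflats in CAT(0) 2-complexes*, Algebr. Geom. Topol. 16 (2016).

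[Bo] K. Borsuk, *Theory of Retracts*, PWN, 1967.

[BC] N. Brady, J. Crisp, *Two-dimensional Artin groups with CAT(0) dimension three*, Geom. Dedicata 94 (2002).

[BH] M. R. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

[Cr] J. Crisp, *On the CAT(0) dimension of 2-dimensional Bestvina–Brady groups*, Algebr. Geom. Topol. 2 (2002), 921–936.

[Fe] H. Federer, *Geometric Measure Theory*, Springer, 1969.

[FSY] K. Fujiwara, T. Shioya, S. Yamagata, *Parabolic isometries of CAT(0) spaces and CAT(0) dimensions*, Algebr. Geom. Topol. 4 (2004), 861–892.

[HM] R. G. Hanlon, E. Martínez-Pedroza, *Lifting group actions, equivariant towers and subgroups of non-positively curved groups*, Algebr. Geom. Topol. 14 (2014).

[HW] W. Hurewicz, H. Wallman, *Dimension Theory*, Princeton, 1941.

[Kl] B. Kleiner, *The local structure of length spaces with curvature bounded above*, Math. Z. 231 (1999).

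[Ku] K. Kuratowski, *Topology*, Vol. II, Academic Press, 1968.

[Ly] A. Lytchak, *Rigidity of spherical buildings and joins*, Geom. Funct. Anal. 15 (2005).

[LN] A. Lytchak, K. Nagano, *Geodesically complete spaces with an upper curvature bound*, Geom. Funct. Anal. 29 (2019).

[LS] A. Lytchak, S. Stadler, *Curvature bounds of subsets in dimension two*, arXiv:2105.00726.

[NSY] K. Nagano, T. Shioya, T. Yamaguchi, *Two-dimensional metric spaces with curvature bounded above I, II*, arXiv:2102.00623 and arXiv:2308.16398.

[PS] A. Petrunin, S. Stadler, *Metric-minimizing surfaces revisited*, Geom. Topol. 23 (2019).
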